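\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sE}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
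\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stability of exceptional bundles]{Stability of exceptional bundles in helices on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J60, 14F08, 16T05, 16S37}

\keywords{Exceptional bundle, helix, slope stability, Manin's Hopf algebra}

\begin{abstract}
Mutations of the collection $(\OO, \OO(1), \ldots, \OO(n))$ produce an infinite family of exceptional vector bundles on the complex projective space~$\PP^n$.
We prove that all these bundles are slope-stable for every~$n$, which was known for $n \le 3$ and for special series of bundles.
More precisely, such a bundle $E$ has no proper nonzero subsheaf $F$ with $\Hom(F,E/F) = 0$.
As the main step, we show that the powers of the augmentation ideal in Manin's Hopf algebra of a polynomial ring have zero intersection.
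\end{abstract}

\maketitle

\section{Introduction}

All varieties and algebras below are defined over~$\CC$.

A vector bundle $E$ on $\PP^n$ is called \textit{exceptional} if $\Hom(E,E) = \CC$ and $\Ext^q(E,E) = 0$ for all $q > 0$.
Gorodentsev and Rudakov~\cite{GR} constructed such bundles by applying mutations to the exceptional collection $(\OO, \OO(1), \ldots, \OO(n))$.
The bundles obtained in this way are called \textit{constructive}; they are the members of the helices generated by the mutated collections.

The \textit{slope} of a nonzero torsion-free sheaf $F$ on $\PP^n$ is $\mu(F) = c_1(F)/\rk F$.
A bundle $E$ is \textit{stable} if $\mu(F) < \mu(E)$ for every subsheaf $F \subset E$ with $0 < \rk F < \rk E$.
A basic question in the theory of helices is whether their members are stable.
To our knowledge, the answer was known in the following cases:
\begin{enumerate}[label=\textup{(C\arabic*)}]
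\item
$n = 2$, by~\cite{Dr, GR}; here exceptional bundles govern the classification of stable sheaves~\cite{DL};

\item
$n = 3$, by a result of Zube~\cite{Zu};

\item
twists of the bundles $\Omega^p$, which are irreducible homogeneous bundles, by~\cite{Ra, Um};

\item
exceptional Steiner bundles and their twists and duals, that is, mutations of a pair of consecutive line bundles; see~\cite{Hu, CHS}.
\end{enumerate}
The proofs for $n \le 3$ rest on Serre duality on a surface (a quartic surface if $n=3$), and they do not carry over to higher dimensions.

In this paper we answer the question for all~$n$: \textit{every constructive exceptional bundle on $\PP^n$ is stable} (Theorem~\ref{thm_stable}).
It is expected that every exceptional bundle on $\PP^n$ is constructive.
That is a separate question, and we do not treat it here.

Let us outline the proof.
The model is Ramanan's argument~\cite{Ra}: a maximal destabilizing subsheaf is preserved by all symmetries, so an irreducible homogeneous bundle is semistable.
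Exceptional bundles are homogeneous, but in general they are reducible (Example~\ref{ex_reducible}).
We therefore replace $\GL_{n+1}$ with Manin's Hopf algebra~$\sH$, the universal Hopf algebra coacting on the homogeneous coordinate ring of~$\PP^n$~\cite{Man}.
Two facts are then needed.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item
A maximal destabilizing subsheaf is preserved by~$\sH$.
It is easily seen to be preserved by the infinitesimal points of~$\sH$, so the issue is to prove that $\sH$ is ``connected''.
This is Theorem~\ref{thm_connected}, an analogue of the theorem of Magnus on free groups~\cite{Mag}.

\item
A constructive exceptional bundle is irreducible with respect to~$\sH$.
To see this, we attach to every helix a fiber functor on the category of $\sH$-comodules.
For a suitable helix, this functor turns the given bundle into a line bundle.
\end{enumerate}
Both parts use the description of $\sH$-comodules due to Raedschelders and Van den Bergh~\cite{RV}.
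The second part adapts to helices their theorem that the comodule category attached to a Koszul Artin--Schelter regular algebra depends only on its global dimension.
The required properties of helices were established by Bondal and Polishchuk~\cite{BP}.

Notation is fixed in~\S\,\ref{sect_notation}, and the results quoted from the literature are collected in~\S\,\ref{sect_preliminaries}.
Our theorems are stated in~\S\,\ref{sect_main}.
In~\S\,\ref{sect_tools} we prepare the tools for their proofs, which occupy~\S\,\ref{sect_proofs}.
Examples are given in~\S\,\ref{sect_examples}, and \S\,\ref{sect_remarks} comments on the scope of the method.

\section{Notation and conventions}
\label{sect_notation}

Sheaves are coherent, and comodules are finite-dimensional left comodules.

$n \ge 1$ and $d = n+1$;

$V$ is a vector space with basis $x_1,\ldots,x_d$;

$A = \bigoplus_k A_k$ is the symmetric algebra of~$V$, and $\PP^n = \operatorname{Proj} A$;

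$A(j)$ is the graded module with $A(j)_k = A_{j+k}$;

$\Lambda^a \subset V^{\otimes a}$ is the space of skew-symmetric tensors;

$x_I \in \Lambda^a$ is the standard basis vector given by an $a$-element set $I \subset \lbrace 1,\ldots,d \rbrace$;

$e_j$, for $2 \le j \le d$, is the operator on $\Lambda^a$ that replaces $x_1$ with $x_j$ in~$x_I$, so that $e_jx_I \ne 0$ exactly when $1 \in I$ and $j \notin I$;

$\sigma \in \GL(V)$ is the cyclic permutation $x_i \mapsto x_{i-1}$, where $x_0 = x_d$;

$X^*$ is the dual of a vector space~$X$, and $Y^\perp \subset X^*$ is the annihilator of $Y \subset X$.

\section{Preliminaries}
\label{sect_preliminaries}

\subsection{Mutations and helices}

For an exceptional pair $(E,F)$ in $D^b(\PP^n)$, the \textit{left} and \textit{right mutations} $L_EF$ and $R_FE$ are, up to shifts, the cones of the canonical morphisms
\[
\RHom(E,F) \otimes E \to F \quad \text{and} \quad E \to \RHom(E,F)^* \otimes F.
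\]
Replacing an adjacent pair $(E,F)$ with $(L_EF,E)$ or $(F,R_FE)$ defines an action of the braid group on $d$ strands on full exceptional collections taken up to shifts.
Put $\mathbf O = (\OO,\ldots,\OO(n))$.
A bundle is constructive if it occurs in $\beta \mathbf O$ for some braid~$\beta$.

\begin{theorem}[{\cite[\S\S\,2--4]{BP}, \cite{Po}}] \label{thm_BP}
Every collection $\beta\mathbf O$ is represented by vector bundles $G_0,\ldots,G_n$.
Define $G_i$ for all $i \in \ZZ$ by $G_{i+d} = G_i(d)$ and put $\mathbb A_{ij} = \Hom(G_j,G_i)$ for $i \ge j$.
Then the following assertions hold.
\begin{enumerate}[label=\textup{(\alph*)},ref=\textup{\alph*}]
\item \label{BP_a}
$\Ext^q(G_j,G_i) = 0$ for $q > 0$ and $i \ge j$.

\item \label{BP_b}
The $\ZZ$-algebra $\mathbb A$ is Koszul.
In other words, it is quadratic, and the subspaces of $\mathbb A_{i,i-1} \otimes \dots \otimes \mathbb A_{j+1,j}$ given by the relations in two adjacent factors generate a distributive lattice.

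\item \label{BP_c}
Let $\Lambda_{ij}$ be the intersection of these subspaces, with $\Lambda_{ij} = \mathbb A_{ij}$ for $i-j \le 1$.
Then $\Lambda_{ij} = 0$ for $i - j > d$.
For $i-j = d$, the space $\Lambda_{ij}$ is spanned by one tensor, which is nondegenerate in $\Lambda_{il} \otimes \Lambda_{lj}$ whenever $i \ge l \ge j$.
\end{enumerate}
\end{theorem}

By a \textit{helix} we mean a sequence $\mathcal G = (G_i)_{i \in \ZZ}$ as in this theorem.
Mutations are canonical, so all the bundles $G_i$ are $\SL(V)$-equivariant.

\subsection{Manin's Hopf algebra}
\label{subsec_Manin}

Let $\sE$ be the universal bialgebra coacting on the graded algebra~$A$; see~\cite{Man}.
The coaction is $\rho(x_j) = \sum_i u_{ji} \otimes x_i$, and $\sE$ is generated by the $u_{ji}$ subject to the relations
\begin{equation} \label{eqn_Manin}
[u_{ji},u_{kl}] + [u_{jl},u_{ki}] = 0.
\end{equation}
\textit{Manin's Hopf algebra} $\sH$ is the Hopf envelope of~$\sE$.
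Recall that it is the free product of bialgebras $\sE_0 = \sE, \sE_1, \ldots$, where $\sE_{i+1}$ is $\sE_i$ with the opposite product and coproduct, modulo the relations saying that the identity maps $\sE_i \to \sE_{i+1}$ satisfy the antipode axioms.

Let $\mathfrak m \subset \sH$ be the kernel of the counit and let $\TT$ be the monoidal category of $\sH$-comodules.
All coactions are denoted by~$\rho$.
The homomorphism $\sH \to \CC[\GL(V)]$ makes each comodule a $\GL(V)$-module.
A comodule has \textit{degree}~$c$ if every scalar $t \in \GL(V)$ acts on it by~$t^c$.

\subsection{Comodules}
\label{subsec_comodules}

Each $\Lambda^a$ is a subcomodule of $V^{\otimes a}$, and $\Lambda^d$ is invertible.
A \textit{word} is an element of the monoid freely generated by $r_1,\ldots,r_{d-1}$ and an invertible letter~$r_d$.
It has a unique expression
\begin{equation} \label{eqn_word}
w = r_d^{k_0} r_{a_1} r_d^{k_1} \cdots r_{a_m} r_d^{k_m}, \qquad 1 \le a_s \le d-1, \quad k_s \in \ZZ.
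\end{equation}
We call $|w| = m$ the \textit{length} and $k_0,\ldots,k_m$ the \textit{exponents} of~$w$.
Substituting $\Lambda^a$ for $r_a$ and taking tensor products gives a comodule~$M(w)$.
As a vector space, we identify it with $\Lambda^{a_1} \otimes \dots \otimes \Lambda^{a_m}$.
These $m$ factors are its \textit{slots}, and the vectors $x_{I_1} \otimes \dots \otimes x_{I_m}$ are \textit{monomials}.
Let $t_w$ be the monomial with $I_s = \lbrace 1,\ldots,a_s \rbrace$ for all~$s$.
It spans the highest weight space of the $\GL(V)$-module~$M(w)$.

Put $r_0 = 1$ and $\bar r = r_d^{-1}$.
Following~\cite[\S\,3]{RV}, let $\mathcal U$ be the monoidal category whose objects are words and whose morphisms are generated by
\[
\phi_{a,b} \colon r_{a+b} \to r_ar_b \ \ (a+b \le d), \qquad
\theta_{a,b} \colon r_a \bar r r_b \to r_{a+b-d} \ \ (a+b \ge d).
\]
Here $\phi_{0,a}$, $\phi_{a,0}$, $\theta_{a,d}$, $\theta_{d,a}$ are identities, and the relations are
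\begin{align}
(\phi_{a,b}r_c) \circ \phi_{a+b,c} &= (r_a\phi_{b,c}) \circ \phi_{a,b+c}, \label{eqn_R1}\\
(r_a\theta_{b,c}) \circ (\phi_{a,b}\bar r r_c) &= \phi_{a,b+c-d} \circ \theta_{a+b,c}, \label{eqn_R2}\\
(\theta_{a,b}r_c) \circ (r_a \bar r\phi_{b,c}) &= \phi_{a+b-d,c} \circ \theta_{a,b+c}, \label{eqn_R3}\\
\theta_{a+b-d,c} \circ (\theta_{a,b}\bar r r_c) &= \theta_{a,b+c-d} \circ (r_a \bar r\theta_{b,c}). \label{eqn_R4}
\end{align}
Then $M$ is a monoidal functor $\mathcal U \to \TT$.
It takes $\phi_{a,b}$ to the inclusion $\Lambda^{a+b} \subset \Lambda^a \otimes \Lambda^b$ and $\theta_{a,b}$ to the contraction determined by~$\Lambda^d$.

For $w$ as in~(\ref{eqn_word}) and $0 < s < m$, there is a morphism $\phi$ into $M(w)$ at the slots $s, s+1$ when $k_s = 0$ and $a_s + a_{s+1} \le d$.
Let $K(w)$ be the sum of the images of these morphisms and put $\nabla(w) = M(w)/K(w)$.
Similarly, there is a morphism $\theta$ out of $M(w)$ when $k_s = -1$ and $a_s+a_{s+1} \ge d$.
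Let $\Delta(w)$ be the intersection of their kernels.
In both cases the other word involved is shorter than~$w$.

\begin{theorem}[{\cite[\S\,1.2 and Theorem~5.1]{RV}}] \label{thm_RV}
The following assertions hold.
\begin{enumerate}[label=\textup{(\alph*)},ref=\textup{\alph*}]
\item \label{RV_a}
$\sH$ is spanned by the matrix coefficients of the comodules~$M(w)$, and its antipode is bijective.

\item \label{RV_b}
The images $L(w)$ of the maps $\Delta(w) \to \nabla(w)$ are precisely the simple comodules.
The kernel and cokernel of $\Delta(w) \to \nabla(w)$ have composition factors $L(w')$ with $|w'| < |w|$.

\item \label{RV_c}
For every word $w$, there is a word $w^*$ and an isomorphism between the dual comodule $M(w)^*$ and $M(w^*)$ that identifies $\Delta(w)^\perp$ with~$K(w^*)$.

\item \label{RV_d}
$M$ induces an equivalence of monoidal triangulated categories between the homotopy category of bounded complexes of finitely generated projective right $\mathcal U$-modules and~$D^b(\TT)$.
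\end{enumerate}
\end{theorem}

\begin{remark} \label{rem_simple}
If all exponents of a word $u$ are zero, then $\Delta(u) = M(u)$, and so $\nabla(u)$ is simple.
This case goes back to Kriegk and Van den Bergh~\cite{KV}.
\end{remark}

\section{Statement of the main results}
\label{sect_main}

\begin{theorem} \label{thm_stable}
For every $n \ge 1$, every constructive exceptional bundle on $\PP^n$ is stable.
\end{theorem}

This follows from a stronger property that does not involve slopes.

\begin{theorem} \label{thm_no_rigid}
Let $E$ be a constructive exceptional bundle on $\PP^n$ and let $F \subset E$ be a subsheaf with $\Hom(F,E/F) = 0$.
Then $F = 0$ or $F = E$.
\end{theorem}

The algebraic ingredient is the next theorem.

\begin{theorem} \label{thm_connected}
In Manin's Hopf algebra $\sH$, one has $\bigcap_N \mathfrak m^N = 0$.
\end{theorem}

\section{Tools}
\label{sect_tools}

\subsection{Infinitesimal points}
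\label{subsec_points}

An \textit{infinitesimal point} of $\sE$ or $\sH$ is an algebra homomorphism $\pi$ from it to a finite-dimensional local algebra~$R$, not necessarily commutative, that reduces to the counit modulo the maximal ideal of~$R$.

\begin{lemma} \label{lemma_extension}
Every infinitesimal point of $\sE$ extends to~$\sH$.
\end{lemma}

\begin{proof}
An infinitesimal point $\pi_i \colon \sE_i \to R$ is invertible for convolution, since it is congruent to the counit modulo a nilpotent ideal.
The convolution inverse of an algebra homomorphism is an antihomomorphism, hence it is an infinitesimal point $\pi_{i+1}$ of $\sE_{i+1}$.
The resulting sequence $\pi_0,\pi_1,\ldots$ respects the relations defining~$\sH$.
\end{proof}

For an infinitesimal point $\pi$ of $\sH$ and $X \in \TT$, put $\rho_\pi = (\pi \otimes 1)\rho \colon X \to R \otimes X$.
A subspace $S \subset X$ is \textit{preserved by}~$\pi$ if $\rho_\pi(S) \subset R \otimes S$.

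A linear form $\lambda$ on $\sH$ acts on every comodule by $(\lambda \otimes 1)\rho$.
Let $\sD$ be the space of forms that vanish on some power of~$\mathfrak m$.
It is closed under convolution, so its operators on a given comodule form an algebra.
By Theorem~\ref{thm_RV}(\ref{RV_a}) the algebra $\sH$ is finitely generated, so each $\sH/\mathfrak m^N$ is finite-dimensional.
Thus a subspace is $\sD$-invariant if and only if it is preserved by all infinitesimal points.
Since the antipode preserves each $\mathfrak m^N$, the annihilator of a $\sD$-invariant subspace is $\sD$-invariant in the dual comodule.

We shall use three sources of infinitesimal points.
In each case, the point is that a finite-dimensional subspace of an algebra injects into its quotient by a high power of an ideal, provided that the powers of this ideal have zero intersection.

Firstly, the group $\GL(V)$ is connected.
Hence on any given comodule each of its elements acts as some element of~$\sD$.

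Secondly, put $\sP = \sE/(u_{21},\ldots,u_{d1})$ and let $\mathfrak n \subset \sP$ be the kernel of the counit.
The relations~(\ref{eqn_Manin}) do not change when $u_{ji}$ is replaced with $u_{ji} - \delta_{ji}$.
So $\sP$ has a grading in which the elements $u_{ji} - \delta_{ji}$ have degree~$1$, whence
\begin{equation} \label{eqn_parabolic}
\bigcap_N \mathfrak n^N = 0.
\end{equation}
Lemma~\ref{lemma_extension} gives infinitesimal points $\pi_N \colon \sH \to \sP/\mathfrak n^N$.

Thirdly, let $\mathsf F$ be the algebra of formal power series in noncommuting variables $z,y_2,\ldots,y_d$ and put $g = 1+z$.
The substitution
\[
x_1 \mapsto g \otimes x_1 + \sum_{j \ge 2} y_j \otimes x_j, \qquad x_i \mapsto 1 \otimes x_i \quad (i \ge 2)
\]
satisfies~(\ref{eqn_Manin}), because only one row of its matrix has nonscalar entries.
Applying Lemma~\ref{lemma_extension} to the truncations of~$\mathsf F$, we get a homomorphism $\sH \to \mathsf F$.
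It coacts on $\Lambda^d$ by~$g$ and on $\Lambda^a$ by
\begin{equation} \label{eqn_elementary}
x_I \mapsto
\begin{cases}
1 \otimes x_I & \text{if } 1 \notin I;\\
g \otimes x_I + \sum_j y_j \otimes e_jx_I & \text{if } 1 \in I.
\end{cases}
\end{equation}
The powers of $g$ are linearly independent in $\CC[[z]]$.
Hence, as in~\cite{Mag}, all the products $\nu = g^{l_0}y_{j_1}g^{l_1}\cdots y_{j_q}g^{l_q}$ with $l_s \in \ZZ$ are linearly independent in~$\mathsf F$.
On any finite direct sum of comodules~$M(w)$, the coaction therefore has the form $\sum_\nu \nu \otimes T_\nu$, and each operator $T_\nu$ comes from~$\sD$.

For $w$ as in~(\ref{eqn_word}) and $\nu = g^{k_0}y_{j_1}g^{k_1} \cdots y_{j_m}g^{k_m}$, formula~(\ref{eqn_elementary}) gives
\begin{equation} \label{eqn_all_slots}
T_\nu = e_{j_1} \otimes \dots \otimes e_{j_m} \quad \text{on } M(w).
\end{equation}
Note that this operator takes each monomial to zero or to a monomial up to sign, and that distinct surviving monomials have distinct images.

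\begin{lemma} \label{lemma_projector}
Let $W$ be a finite set of words of length at most~$m$ and let $w \in W$ have length~$m$.
Then some element of $\sD$ acts by zero on $M(w')$ for all $w' \in W \setminus \lbrace w \rbrace$ and acts on $M(w)$ as the coordinate projection onto~$\CC t_w$.
\end{lemma}

\begin{proof}
Take $\nu$ as in~(\ref{eqn_all_slots}) with $j_s = a_s+1$.
Then $T_\nu$ vanishes on $M(w')$ unless $w'$ has the same length and exponents as~$w$, in which case it is given by~(\ref{eqn_all_slots}).
If $\sigma e_{a+1}$ takes a vector $x_I \in \Lambda^b$ of weight $(\chi_1,\ldots,\chi_d)$ to a nonzero vector, then the weight $\chi'$ of the latter satisfies $\chi'_d = 0$ and $\chi'_i = \chi_{i+1} + \delta_{ia}$ for $i < d$.
After $d$ such steps the weight is that of $x_{\lbrace 1,\ldots,a \rbrace}$, and this vector is fixed up to sign.
So $(\sigma e_{a+1})^d$ is zero on $\Lambda^b$ for $b \ne a$, and on $\Lambda^a$ it is the projection onto $\CC x_{\lbrace 1,\ldots,a \rbrace}$ up to sign.
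Thus $\pm(\sigma T_\nu)^d$ is the required operator.
\end{proof}

\begin{lemma} \label{lemma_contraction}
Let $R$ be a finite-dimensional local algebra and let $X,Y$ be finite-dimensional vector spaces.
Let $\rho_X \colon X \to R \otimes X$ and $\rho_Y \colon Y \to R \otimes Y$ be linear maps congruent to the identity modulo the maximal ideal.
Suppose that $S \subset X \otimes Y$ is preserved by the product of $\rho_X$ and~$\rho_Y$.
Then the smallest subspaces $X' \subset X$ and $Y' \subset Y$ with $S \subset X' \otimes Y'$ are preserved by $\rho_X$ and~$\rho_Y$, respectively.
\end{lemma}

\begin{proof}
Choose a basis $(f_j)$ of $Y$ and write $\rho_Y(f_j) = \sum_i b_{ji} \otimes f_i$.
For $\sum_j v_j \otimes f_j \in S$ we have $\sum_j \rho_X(v_j)b_{ji} \in R \otimes X'$ for all~$i$.
The matrix $(b_{ji})$ is congruent to the identity and hence invertible, so $\rho_X(v_j) \in R \otimes X'$.
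The vectors $v_j$ obtained in this way span~$X'$.
The argument for $Y'$ is symmetric.
\end{proof}

\subsection{The fiber functor of a helix}

Let $\mathcal B$ be the category of matrices $X = (X_{ij})_{i,j \in \ZZ}$ of finite-dimensional $\SL(V)$-modules with finitely many nonzero diagonals.
It is an abelian rigid monoidal category for the product $(X \otimes Y)_{ij} = \bigoplus_l X_{il} \otimes Y_{lj}$.

\begin{proposition} \label{prop_fiber}
For every helix $\mathcal G$, there is an exact monoidal functor $\omega \colon \TT \to \mathcal B$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},ref=\textup{\alph*}]
\item \label{fiber_a}
$\omega(A_{i-j})_{ij} = \mathbb A_{ij}$ for $i \ge j$, compatibly with the multiplications.

\item \label{fiber_b}
If $X \ne 0$ has degree~$c$, then $\omega(X)_{ij} \ne 0$ exactly when $i - j = c$.
\end{enumerate}
\end{proposition}

\begin{proof}
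\textit{Step}~1.
We first define a monoidal functor $\mathcal U \to \mathcal B$.
Send $r_a$ to the matrix whose only nonzero entries are the $\Lambda_{i,i-a}$, and send the $\phi_{a,b}$ to the inclusions.
We keep the same letters for the images.
Then (\ref{eqn_R1}) holds.
By Theorem~\ref{thm_BP}(\ref{BP_c}), the object $r_d$ is invertible and the formula
\[
f \mapsto f^\sharp = (f r_{d-b}) \circ (X \bar r \phi_{b,d-b})
\]
gives a bijection from morphisms $X \bar r r_b \to Y$ to morphisms $X \to Y r_{d-b}$.
Define $\theta_{a,b}$ by $\theta_{a,b}^\sharp = \phi_{a+b-d,d-b}$; then $\theta_{a,d}$ and $\theta_{d,a}$ are identities.
By~(\ref{eqn_R1}), the operation $\sharp$ turns both sides of~(\ref{eqn_R2}) into the inclusion $r_{a+b} \to r_ar_{b+c-d}r_{d-c}$, and both sides of~(\ref{eqn_R3}) into the inclusion $r_a \to r_{a+b-d}r_cr_{d-b-c}$.
It turns (\ref{eqn_R4}) into (\ref{eqn_R3}) for the triple $(a,b+c-d,d-c)$.
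So all the relations hold.

By Theorem~\ref{thm_RV}(\ref{RV_d}), this functor extends to a monoidal triangulated functor $\omega \colon D^b(\TT) \to D^b(\mathcal B)$.

\textit{Step}~2.
We show that $\omega(\nabla(w))$ and $\omega(\Delta(w))$ lie in~$\mathcal B$.
First let $u = r_{a_1}\cdots r_{a_p}$.
For $J \subset \lbrace 1,\ldots,p-1 \rbrace$, let $u_J$ be obtained by merging the letters $s$ and $s+1$ for all $s \in J$ and adding their indices, with the convention that $r_a$ is the zero object for $a > d$.
The morphisms $\phi$ make the $u_J$ into a cube; let $C(u)$ be its total complex, with $u$ in degree~$0$.
Both in $\TT$ and in~$\mathcal B$, the object given by $u_J$ is the intersection of the subobjects given by $u_{\lbrace s \rbrace}$ with $s \in J$.
These subobjects generate a distributive lattice, because $A$ and $\mathbb A$ are Koszul.
By~\cite[Ch.~1, Proposition~7.2]{PP}, both realizations of $C(u)$ have cohomology only in degree~$0$.
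The first one is thus a resolution of~$\nabla(u)$, and the second one shows that $\omega(\nabla(u)) \in \mathcal B$.

An arbitrary $\nabla(w)$ is a tensor product of such comodules $\nabla(u)$ and powers of~$\Lambda^d$.
By Theorem~\ref{thm_RV}(\ref{RV_c}), $\Delta(w)$ is dual to $\nabla(w^*)$.
Since $\omega$ preserves tensor products and duals, the claim follows.

\textit{Step}~3.
We prove $\omega(L(w)) \in \mathcal B$ by induction on~$|w|$.
By Theorem~\ref{thm_RV}(\ref{RV_b}) and the induction hypothesis, $\omega$ takes the kernel of $\Delta(w) \to L(w)$ into~$\mathcal B$, so $\omega(L(w))$ has no cohomology in positive degrees.
The cokernel of $L(w) \to \nabla(w)$ shows in the same way that it has none in negative degrees.
Hence $\omega$ restricts to an exact functor $\TT \to \mathcal B$.

Now (\ref{fiber_a}) holds because $A$ and $\mathbb A$ are quadratic.
If $X$ has degree~$c$, then its composition factors are subquotients of comodules $M(w)$ of degree~$c$, so $\omega(X)$ is supported on the diagonal $i-j = c$.
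If moreover $X \ne 0$, then the coevaluation embeds the unit object into $X \otimes Y$, where $Y$ is a dual of~$X$.
By exactness, every row of $\omega(X)$ is nonzero.
This proves~(\ref{fiber_b}).
\end{proof}

\subsection{Universal mutations}

A \textit{free complex of type}~$c$ is a bounded complex $P$ of graded right $A$-modules, with differentials commuting with the coaction, whose terms have the form $\bigoplus_{j=0}^n X_j \otimes A(j)$ with $X_j \in \TT$ of degree $c-j$.
Let $\widetilde P$ be the associated complex of sheaves on~$\PP^n$.

Fix a helix $\mathcal G$ with its functor~$\omega$.
A morphism $X \otimes A(i) \to Y \otimes A(j)$ is the same as a comodule map $X \to Y \otimes A_{j-i}$.
In type~$c$ it yields a map $\omega(X)_{ci} \to \omega(Y)_{cj} \otimes \Hom(G_i,G_j)$.
So $P$ also defines a complex $P_{\mathcal G}$ of $\SL(V)$-equivariant bundles with terms $\bigoplus_j \omega(X_j)_{cj} \otimes G_j$.
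Let $P_k$ be the $k$th graded component of~$P$; it is a complex of comodules of degree $c+k$.
Proposition~\ref{prop_fiber}(\ref{fiber_a}) gives
\begin{equation} \label{eqn_components}
\omega(P_k)_{c,-k} = \Hom^\bullet(G_{-k},P_{\mathcal G}) \qquad (k \ge 0),
\end{equation}
compatibly with the actions of $\SL(V)$ and~$\mathbb A$.
By Theorem~\ref{thm_BP}(\ref{BP_a}), this complex computes $\RHom(G_{-k},P_{\mathcal G})$.

\begin{proposition} \label{prop_lift}
For every constructive exceptional bundle~$E$, there exist a free complex $P$ and a helix $\mathcal G$ such that $\widetilde P$ is quasi-isomorphic to~$E$ and $P_{\mathcal G}$ is quasi-isomorphic to a shift of a line bundle.
\end{proposition}

\begin{proof}
Put
\[
\iHom(X \otimes A(i), Y \otimes A(j)) = Y \otimes A_{j-i} \otimes X^\vee,
\]
where $X^\vee$ is the dual equipped with an evaluation $X^\vee \otimes X \to \CC$.
For free complexes $P,P'$ of types $c,c'$, this defines a complex $Z = \iHom(P,P')$ of comodules of degree $c'-c$, together with an evaluation morphism $Z \otimes P \to P'$.
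By adjunction we also get $P \to {}^\vee Z \otimes P'$, where ${}^\vee Z$ is the dual on the other side.
Let $L_PP'$ and $R_{P'}P$ be the cones of these two morphisms.
They are free complexes of types $c'$ and~$c$, respectively.

For any helix $\mathcal G$, the functor $\omega$ preserves tensor products, duals and evaluations.
Hence $\omega(Z)_{c'c} = \Hom^\bullet(P_{\mathcal G},P'_{\mathcal G})$.
There are no higher extensions among $G_0,\ldots,G_n$, so this complex computes $\RHom(P_{\mathcal G},P'_{\mathcal G})$.
Thus $P \mapsto P_{\mathcal G}$ takes the two operations above to the usual mutations.
The same holds for $P \mapsto \widetilde P$.

Now suppose that $E$ is the $i$th member of $\beta\mathbf O$, and let $\mathcal G$ be the helix with $(G_0,\ldots,G_n) = \beta^{-1}\mathbf O$.
Write $\beta$ as a product of left and right mutations, apply them to $(A(0),\ldots,A(n))$, and let $P$ be the $i$th member of the result.
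Up to shifts, $\widetilde P$ is~$E$ and $P_{\mathcal G}$ is the $i$th member of $\beta\beta^{-1}\mathbf O = \mathbf O$.
It remains to shift~$P$.
\end{proof}

\section{Proofs of the main results}
\label{sect_proofs}

\subsection{Invariant subspaces}

We say that a monomial \textit{occurs} in a subspace $S \subset M(w)$ if it has a nonzero coefficient in some vector of~$S$.

\begin{proposition} \label{prop_key}
Let $S \subset M(w)$ be a $\sD$-invariant subspace with $S \not\subset K(w)$.
Then $t_w \in S$.
\end{proposition}

\begin{proof}
Write $w$ as in~(\ref{eqn_word}) and use induction on~$m$, the case $m = 0$ being trivial.
Let $p \le m$ be the largest integer with $k_1 = \dots = k_{p-1} = 0$; thus $p = m$ or $k_p \ne 0$.
Put $u = r_{a_1} \cdots r_{a_p}$ and write $w = w_1w_2$ with $w_1 = r_d^{k_0}u$.
Then
\[
K(w) = K(w_1) \otimes M(w_2) + M(w_1) \otimes K(w_2).
\]

\textit{Step}~1.
Let $\overline S$ be the image of $S$ in $\nabla(w_1) \otimes M(w_2)$, and let $Y' \subset M(w_2)$ be the smallest subspace with $\overline S \subset \nabla(w_1) \otimes Y'$.
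It is $\sD$-invariant by Lemma~\ref{lemma_contraction} and is not contained in~$K(w_2)$.
By induction, $t_{w_2} \in Y'$.

\textit{Step}~2.
Let $Y$ be the quotient of $M(w_2)$ by the span of all monomials in which some slot does not contain~$x_1$.
This span is preserved by the points $\pi_N$ of~\S\,\ref{subsec_points}, since they preserve $\langle x_2,\ldots,x_d \rangle$.
So each $\rho_{\pi_N}$ descends to~$Y$.
Let $X' \subset M(w_1)$ be the smallest subspace such that the image of $S$ in $M(w_1) \otimes Y$ lies in $X' \otimes Y$.
The image of $t_{w_2}$ in $Y$ is nonzero, so $X' \not\subset K(w_1)$ by Step~1.
By Lemma~\ref{lemma_contraction}, $X'$ is preserved by every~$\pi_N$.

The coactions on $M(w_1)$ and $M(u)$ differ by an invertible left factor.
So we may regard $X'$ as a subspace of $M(u)$ that is preserved by every $\pi_N$ and is not contained in~$K(u)$.
The coaction on $M(u)$ is defined over~$\sE$.
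By~(\ref{eqn_parabolic}), $X'$ is invariant under every linear form on $\sE$ that factors through~$\sP$.

\textit{Step}~3.
Let $b \in M(u)$ be the monomial with $I_s = \lbrace 2,\ldots,a_s+1 \rbrace$ for $s = 1,\ldots,p$.
It contains $x_2$ in every slot.
The image of $\phi$ involves only products $x_I \otimes x_J$ with disjoint $I$ and~$J$, so $b$ does not occur in~$K(u)$.
Take $v \in X' \setminus K(u)$.
By Remark~\ref{rem_simple}, there is a linear form $\lambda$ on $\sE$ with $\lambda v \equiv b \pmod{K(u)}$.

Let $q$ be the projection of $V$ onto $\langle x_2,\ldots,x_d \rangle$ along~$x_1$, acting also on $A$ and~$M(u)$.
Let $\kappa$ be the endomorphism of the algebra $\sE$ defined by $(\kappa \otimes 1)\rho = (1 \otimes q)\rho$ on~$A$.
It kills all the $u_{j1}$ and hence factors through~$\sP$.
By Step~2, $X'$ contains the vector $(\lambda \circ \kappa)v = q(\lambda v)$, whose coefficient at $b$ equals~$1$.
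Therefore a monomial $b \otimes b'$ occurs in~$S$, where $b' \in M(w_2)$ contains $x_1$ in every slot.

\textit{Step}~4.
We claim that some monomial containing $x_2$ in every slot occurs in~$S$.
This is clear if $p = m$, so assume $p < m$; then $k_p \ne 0$.
Since $S$ is $\GL(V)$-invariant, there is a weight vector $v' \in S$ with a nonzero coefficient at $b \otimes b'$.
Every monomial of $v'$ contains $x_1$ in exactly $m-p$ slots.

For $s > p$, let $x_{I_s}$ be the $s$th slot of $b \otimes b'$.
Put $j_s = 2$ if $2 \notin I_s$, and otherwise choose any $j_s \notin I_s$, which is possible as $a_s < d$.
Consider
\[
\nu = g^{k_0+k_p}\, y_{j_{p+1}}\, g^{k_{p+1}} \cdots y_{j_m}\, g^{k_m}.
\]
This product has $m-p$ letters~$y_j$.
For a monomial of $v'$ to contribute to $T_\nu v'$, each of its slots containing $x_1$ must therefore supply such a letter in~(\ref{eqn_elementary}).
If one of these slots is among the first~$p$, then the resulting product begins with $g^{k_0}y_j$ for some~$j$, and it differs from $\nu$ because $k_p \ne 0$.
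Consequently,
\[
T_\nu v' = (1 \otimes \dots \otimes 1 \otimes e_{j_{p+1}} \otimes \dots \otimes e_{j_m})v'.
\]
This vector lies in~$S$.
The image of $b \otimes b'$ has a nonzero coefficient in it and contains $x_2$ in every slot, as claimed.

\textit{Step}~5.
Interchanging $x_1$ and $x_2$, we find a monomial $x_{I_1} \otimes \dots \otimes x_{I_m}$ occurring in $S$ with $1 \in I_s$ for all~$s$.
Let $j_s$ be the smallest positive integer outside~$I_s$, and apply the operator~(\ref{eqn_all_slots}) followed by~$\sigma$.
We get a monomial occurring in $S$ whose $s$th slot is given by the set
\[
\lbrace 1,\ldots,j_s-1 \rbrace \cup \lbrace i - 1 \mid i \in I_s, \ i > j_s \rbrace.
\]
This set again contains~$1$.
It equals $I_s$ if $I_s = \lbrace 1,\ldots,a_s \rbrace$, and it has a smaller sum otherwise.
Repeating the operation, we conclude that $t_w$ occurs in~$S$.
Its weight space is one-dimensional, so $t_w \in S$.
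\end{proof}

\begin{corollary} \label{crl_spans}
Let $t_w^* \in M(w)^*$ be the coefficient at~$t_w$.
Then the space $t_w^* \circ \sD$ contains $K(w)^\perp$, and the space $\sD t_w$ contains~$\Delta(w)$.
\end{corollary}

\begin{proof}
The common kernel of the forms in $t_w^* \circ \sD$ is $\sD$-invariant and does not contain~$t_w$.
By Proposition~\ref{prop_key} it lies in~$K(w)$, which gives the first assertion.

Regard $(\sD t_w)^\perp$ as a $\sD$-invariant subspace of~$M(w^*)$.
The simple $\GL(V)$-submodules generated by $t_w$ and $t_{w^*}$ have multiplicity one and are dual to each other.
The first one lies in $\sD t_w$, so $t_{w^*} \notin (\sD t_w)^\perp$.
By Proposition~\ref{prop_key} and Theorem~\ref{thm_RV}(\ref{RV_c}), $(\sD t_w)^\perp \subset K(w^*) = \Delta(w)^\perp$.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\textup{\ref{thm_connected}}]
Let $c_w \colon M(w)^* \otimes M(w) \to \sH$ be the matrix coefficient map.
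Let $\sH_m$ be the sum of the images of the $c_w$ with $|w| \le m$, and put $\sH_{-1} = 0$.
By Theorem~\ref{thm_RV}(\ref{RV_a}), $\sH$ is the union of the~$\sH_m$.
So it suffices to show that every $h \in \sH_m \cap \bigcap_N \mathfrak m^N$ lies in $\sH_{m-1}$.

Write $h = \sum_{w \in W} c_w(h_w)$, where $W$ is a finite set of words of length at most~$m$.
Fix $w \in W$ of length~$m$ and write $h_w = \sum_i f_i \otimes v_i$.
Let $\varepsilon \in \sD$ be given by Lemma~\ref{lemma_projector}.
For any $\alpha,\alpha' \in \sD$, the composite operator $\alpha\varepsilon\alpha'$ comes from an element of~$\sD$, and this element vanishes at~$h$.
This means that
\[
\sum_i f_i(\alpha t_w)\; t_w^*(\alpha' v_i) = 0.
\]
By Corollary~\ref{crl_spans}, $h_w$ annihilates $\Delta(w) \otimes K(w)^\perp$, that is,
\[
h_w \in \Delta(w)^\perp \otimes M(w) + M(w)^* \otimes K(w).
\]
The space $\Delta(w)^\perp$ is spanned by forms that factor through morphisms to comodules $M(w')$ with $|w'| < m$.
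The space $K(w)$ is spanned by images of morphisms from such comodules.
Hence $c_w(h_w) \in \sH_{m-1}$, and so $h \in \sH_{m-1}$.
\end{proof}

\begin{corollary} \label{crl_subcomodule}
Every $\sD$-invariant subspace $S$ of a comodule $X$ is a subcomodule.
\end{corollary}

\begin{proof}
The matrix entries of the map $S \to \sH \otimes (X/S)$ lie in every~$\mathfrak m^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm_no_rigid}}]
Assume $F \ne 0$.
Take $P$ and $\mathcal G$ from Proposition~\ref{prop_lift}, let $c$ be the type of~$P$, and put $Q = H^0(P)$.
Then $Q$ is a finitely generated graded $A$-module with a compatible coaction of~$\sH$, and its associated sheaf is~$E$.
Let $Q'$ be the kernel of the natural map
\[
Q \to \bigoplus_k H^0(\PP^n,(E/F)(k)).
\]
The sheaves associated with $Q'$ and $Q'' = Q/Q'$ are $F$ and $E/F$, and $Q''$ has no nonzero submodule of finite length.
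Since $\Hom(F,E/F) = 0$, every degree-preserving homomorphism of $A$-modules $Q' \to Q''$ is zero.

\textit{Step}~1.
We show that each $Q'_k$ is a subcomodule of~$Q_k$.
Let $\pi \colon \sH \to R$ be an infinitesimal point and let $\mathfrak r$ be the maximal ideal of~$R$.
The right $(R \otimes A)$-module $R \otimes Q''$ is an $A$-module via the algebra homomorphism $\rho_\pi \colon A \to R \otimes A$.
For this structure, the map $Q' \to R \otimes Q''$ induced by $\rho_\pi$ is $A$-linear.
The submodules $\mathfrak r^i \otimes Q''$ form a finite filtration whose quotients are direct sums of copies of $Q''$ with its original structure.
Hence this map is zero.
So $Q'_k$ is $\sD$-invariant, and Corollary~\ref{crl_subcomodule} applies.

\textit{Step}~2.
We may now apply the functor $\omega$ of~$\mathcal G$ to $Q' \subset Q$.
The complex $P_{\mathcal G}$ is quasi-isomorphic to $\mathcal L[t]$ for an $\SL(V)$-equivariant line bundle $\mathcal L$ and some $t \in \ZZ$.
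By exactness of $\omega$ and~(\ref{eqn_components}),
\[
\omega(Q_k)_{c,-k} = \Ext^t(G_{-k},\mathcal L) \qquad (k \ge 0).
\]
For large $k$, the left-hand side is nonzero by Proposition~\ref{prop_fiber}(\ref{fiber_b}).
Since $G_{-k-d} = G_{-k}(-d)$, Serre vanishing forces $t = 0$.

Choose $k \ge 0$ with $Q'_k \ne 0$.
Again by Proposition~\ref{prop_fiber}(\ref{fiber_b}), $U = \omega(Q'_k)_{c,-k}$ is a nonzero $\SL(V)$-submodule of $\Hom(G_{-k},\mathcal L)$.
The image of the evaluation map $U \otimes G_{-k} \to \mathcal L$ is a nonzero $\SL(V)$-invariant subsheaf of a line bundle, so this map is surjective.
Serre vanishing for its kernel shows that
\[
U \otimes \Hom(G_{-l},G_{-k}) \to \Hom(G_{-l},\mathcal L)
\]
is surjective for all large~$l$.
As $Q'$ is an $A$-submodule, the image of this map lies in $\omega(Q'_l)_{c,-l}$.
Thus $\omega(Q''_l)_{c,-l} = 0$, and Proposition~\ref{prop_fiber}(\ref{fiber_b}) gives $Q''_l = 0$ for all large~$l$.
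Hence $F = E$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm_stable}}]
Let $E$ be a constructive exceptional bundle.
Its maximal destabilizing subsheaf $F$ with respect to slope satisfies $\Hom(F,E/F) = 0$.
By Theorem~\ref{thm_no_rigid} we have $F = E$, so $E$ is semistable.

Semistable sheaves of slope $\mu(E)$, taken modulo sheaves supported in codimension at least~$2$, form an abelian category of finite length whose simple objects are the stable sheaves; see~\cite[\S\,1.6]{HL}.
In this category, choose a simple subobject $F_0 \subset E$.
Let $F \subset E$ be the largest subobject all of whose composition factors are isomorphic to~$F_0$, and represent it by a saturated subsheaf.
By maximality, there is no nonzero morphism $F \to E/F$ in this category.
Since $E/F$ is torsion-free, there is no nonzero morphism of sheaves either, and Theorem~\ref{thm_no_rigid} gives $F = E$.

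In particular, $F_0$ is also a quotient of~$E$.
The composition $E \to F_0 \to E$ is an endomorphism of rank $\rk F_0$ defined outside a subset of codimension at least~$2$.
It extends to $\PP^n$ because $E$ is locally free, so it is a nonzero scalar.
Thus $\rk F_0 = \rk E$, and $E$ is stable.
\end{proof}

\section{Examples}
\label{sect_examples}

The first two examples illustrate the difference between $\GL(V)$ and~$\sH$, and the third one shows a bundle covered by Theorem~\ref{thm_stable}.

\begin{example}
Let $w = r_1r_d^kr_1$ and $v = x_1 \otimes x_2 - x_2 \otimes x_1 \in M(w)$.
By~(\ref{eqn_elementary}), the coefficient at $x_2 \otimes x_2$ in the image of $v$ equals $y_2g^k - g^ky_2$.
For $k \ne 0$ it is nonzero, so the $\GL(V)$-submodule of skew-symmetric tensors is not $\sD$-invariant.
For $k = 0$ this submodule is~$K(w)$, in agreement with Proposition~\ref{prop_key}.
\end{example}

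\begin{example} \label{ex_reducible}
Let $n \ge 2$.
The left mutation of the pair $(\Omega^1(1),\OO)$ is the kernel $E$ of the evaluation map $V^* \otimes \Omega^1(1) \to \OO$.
It has rank $n^2+n-1$.
The tautological embedding $\OO(-1) \subset V^* \otimes \OO$ gives a homogeneous subbundle $\Omega^1 \subset E$.
So the argument of~\cite{Ra} already fails for this bundle.
By the proof of Theorem~\ref{thm_no_rigid}, this subbundle is not preserved by~$\sH$.
\end{example}

\begin{example}
On $\PP^4$, the pair $(\Omega^3(3),\Omega^2(2))$ has a $5$-dimensional space of morphisms.
Its right mutation is given by
\[
0 \to \Omega^3(3) \to \Omega^2(2)^{\oplus 5} \to E \to 0.
\]
Here $\rk E = 26$ and $c_1(E) = -12$.
These numbers are not coprime, so the stability of~$E$ does not follow from its semistability for numerical reasons.
\end{example}

\section{Concluding remarks}
\label{sect_remarks}

The assumption that $E$ is constructive enters our proof only through Proposition~\ref{prop_lift}.
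For $n = 2$ it holds for all exceptional bundles~\cite{Dr, GR}, and for $n = 3$ it holds for all members of full exceptional collections~\cite{NV}.
In general, Theorem~\ref{thm_stable} reduces the stability of arbitrary exceptional bundles on $\PP^n$ to their constructivity.

Step~1 in the proof of Theorem~\ref{thm_no_rigid} applies to any finitely generated graded $A$-module with a compatible coaction of~$\sH$.
It shows that the Harder--Narasimhan filtration of the associated sheaf is preserved by~$\sH$.
Thus the semistability of such a sheaf can be tested on $\sH$-invariant subsheaves alone.

\end{document}
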